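\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\begin{document}

\title{Deforming Nonpositive to Negative Sectional Curvature on 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{The deformation problem}

We determine when a metric of nonpositive sectional curvature on a closed 3-manifold can be perturbed to have negative sectional curvature. Preissmann's theorem rules this out if the fundamental group contains $\mathbb{Z}^{2}$, and we shall prove that there is no other obstruction. For closed surfaces with negative Euler characteristic a conformal change suffices. Aubin \cite{Aubin} and Ehrlich \cite{Ehrlich} deformed Ricci curvature which has one sign, and is definite at a point, to definite Ricci curvature, but Ehrlich found that such local deformations do not in general work for the sectional curvature. For nonnegative sectional curvature in dimension 3 the problem is solved by Hamilton's Ricci flow \cite{Hamilton}, which however need not preserve nonpositive curvature. In the absence of $\mathbb{Z}^{2}$, geometrization \cite{Perelman}, \cite{BBBMP} provides a hyperbolic metric, but it does not provide negatively curved metrics near the given one. Farrell and Ontaneda \cite{FO} compared the spaces of negatively and of nonpositively curved metrics in dimensions $n\geq10$, and drew attention to the instability of the second condition. We shall describe the relation between these two spaces when $n=3$.

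Manifolds are connected, and metrics are smooth. Our sign convention is $R(u,v,v,u)=K(\sigma)\left\vert u\wedge v\right\vert ^{2}$, where $u,v$ span the plane $\sigma$. For a symmetric 2-tensor $h$ let
\[
\mathcal{K}_{g}(h)(u,v)=-\left.  \frac{d}{dt}\right\vert _{t=0}R_{g+th}(u,v,v,u).
\]
This is a quadratic form in $u\wedge v$. Once a metric $g$ is fixed, $\mathcal{K}_{g^{\prime}}(h)(\sigma)$ will denote the value on a $g$-orthonormal basis of $\sigma$, even if $g^{\prime}\neq g$.

\begin{theorem}
\label{main}If $(M,g)$ is a closed $3$-manifold with nonpositive sectional curvature, then the following are equivalent.

\begin{enumerate}
\item $\pi_{1}(M)$ has no subgroup isomorphic to $\mathbb{Z}^{2}$.

\item There is a smooth $h$ with $\mathcal{K}_{g}(h)(\sigma)>0$ for every tangent plane $\sigma$.

\item There are a smooth $h$ and $c>0$ such that $g+th$ has sectional curvature at most $-ct$ for all small $t>0$.
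\end{enumerate}
\end{theorem}

Note that the curvature is not assumed to be negative definite at any point. Metrics for which it never is do occur on hyperbolic manifolds. The sphere $S^{3}$ has a Euclidean cone metric with angle $2\pi/3$ along the figure-eight knot, and for $n\geq4$ the $n$-fold cyclic branched cover is hyperbolic \cite{HKM}. The lifted metric has cone angle $2\pi n/3>2\pi$. Rounding off the cone gives a nonpositively curved metric which is flat outside a thin tube and is locally a product inside it.

Let $\mathcal{M}^{<0}$ and $\mathcal{M}^{\leq0}$ be the spaces of negatively and nonpositively curved metrics on $M$, with the $C^{\infty}$ topology.

\begin{corollary}
\label{spaces}If $M$ is a closed hyperbolic $3$-manifold, then $\mathcal{M}^{\leq0}$ is the closure of $\mathcal{M}^{<0}$ and is locally contractible, and the inclusion $\mathcal{M}^{<0}\subset\mathcal{M}^{\leq0}$ is a homotopy equivalence.
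\end{corollary}

Taylor's formula gives
\begin{equation}
R_{g+th}(u,v,v,u)\leq R_{g}(u,v,v,u)-t\,\mathcal{K}_{g}(h)(u,v)+Ct^{2}
\label{taylor}
\end{equation}
for orthonormal $u,v$ and small $t$, locally uniformly in $(g,h)$. Hence the second statement of the theorem implies the third, and the third implies the first by Preissmann's theorem. It remains to deduce the second from the first. If this fails, we obtain a measure on the planes of zero curvature and from it a degenerate elliptic operator. A formula of Reilly type shows that this operator conducts nothing across a quasi-Fuchsian surface. There are enough such surfaces to enclose any compact set in the universal cover, and this contradicts the convexity of the distance function.

Tensors $h$ as in the second statement can be averaged over a deck group, so we assume from now on that $M$ is orientable and satisfies the first statement. Write $M=X/\Gamma$, where $X$ is the universal cover. Objects on $M$ are lifted to covering spaces without change of notation. If $\rho$ is the distance from a point of $X$, then $\nabla^{2}\rho^{2}\geq2g$.

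\section{The dual measure}

First variations of curvature on planes of zero curvature were studied by Bourguignon, Deschamps and Sentenac \cite{BDS} and by Strake \cite{Strake}, who found that totally geodesic flat tori are an obstruction. We need only two kinds of variations.

\begin{lemma}
\label{variations}For a function $f$ and a metric $g^{\prime}$ near $g$ we have

\begin{enumerate}
\item $\mathcal{K}_{g^{\prime}}(df\otimes df)(\sigma)=-\det\left(  \left.  \nabla^{\prime}df\right\vert _{\sigma}\right)  $, where $\nabla^{\prime}$ is the connection of $g^{\prime}$

\item $\mathcal{K}_{g}(fg)(\sigma)=\frac{1}{2}\tr_{\sigma}\nabla^{2}f-fK(\sigma)$

\item $\left\vert \mathcal{K}_{g^{\prime}}(h)-\mathcal{K}_{g}(h)\right\vert \leq C\left\Vert g^{\prime}-g\right\Vert _{C^{1}}\left(  \left\vert h\right\vert +\left\vert \nabla h\right\vert \right)  $.
\end{enumerate}
\end{lemma}

\begin{proof}
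The metric $g^{\prime}+t\,df\otimes df$ is induced on the graph of $\sqrt{t}f$ in $M\times\mathbb{R}$, so the first identity is the Gauss equation. The second is the formula for a conformal change. In coordinates, $R_{ijk\ell}$ is a constant coefficient combination of second derivatives of the metric plus a smooth function of the metric and its first derivatives. Linearizing gives the third statement.
\end{proof}

\medskip

Suppose that no $\mathcal{K}_{g}(h)$ is everywhere positive. We shall reach a contradiction in Section \ref{final}. Let $G$ be the compact bundle of tangent planes of $M$. The functions $\mathcal{K}_{g}(h)$ form a subspace of $C^{0}(G)$ which misses the open cone of positive functions. We apply the Hahn--Banach theorem, as in Sullivan's theory of cycles \cite{Sullivan}, to get a probability measure $m$ on $G$ such that
\begin{equation}
\int_{G}\mathcal{K}_{g}(h)\,dm=0\quad\text{for all }h. \label{dual}
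\end{equation}
By summing over sheets, the same holds for compactly supported $h$ on any covering space of $M$.

\begin{lemma}
\label{density}The sectional curvature vanishes on the support of $m$. The planes based in any ball of radius $r\leq1$ have measure at most $Cr^{2}$.
\end{lemma}

\begin{proof}
Taking $h=g$ gives $\int K\,dm=0$, and $K\leq0$. Taking $h=fg$ then gives $\int\tr_{\sigma}\nabla^{2}f\,dm=0$ for compactly supported $f$ on $X$. Let $f=\chi(\rho)\log(\rho^{2}+r^{2})$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Where $\rho\leq1$ we have
\[
\tr_{\sigma}\nabla^{2}f\geq\frac{4}{\rho^{2}+r^{2}}-\frac{4\rho^{2}}{(\rho^{2}+r^{2})^{2}}=\frac{4r^{2}}{(\rho^{2}+r^{2})^{2}},
\]
which is at least $r^{-2}$ for $\rho\leq r$. The region $1\leq\rho\leq2$ contributes a bounded amount to the integral.
\end{proof}

\section{Smoothing the measure}

We average $m$ over diffeomorphisms, in the manner of de Rham. An orientable 3-manifold has a global orthonormal frame $\xi_{1},\xi_{2},\xi_{3}$. For small $\varepsilon>0$ and $a\in\mathbb{R}^{3}$ with $\left\vert a\right\vert \leq\varepsilon$, the map
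\[
\Psi_{a}(x)=\exp_{x}\left(  \textstyle\sum a_{i}\xi_{i}(x)\right)
\]
is a diffeomorphism, and $g_{a}=(\Psi_{a})_{\ast}g$ satisfies $\left\Vert g_{a}-g\right\Vert _{C^{1}}\leq C\varepsilon$. Let $\eta_{\varepsilon}(a)=\varepsilon^{-3}\eta(a/\varepsilon)$ be a standard mollifier supported in $\left\vert a\right\vert <\varepsilon$.

Given nearby points $x,y$, define $a=a(x,y)$ by $\Psi_{a}(x)=y$, and let $j(x,y)$ be the absolute value of the Jacobian of $y\mapsto a(x,y)$. If $\sigma$ is a plane at $x$, let $J$ be the factor by which $d\Psi_{a}$ multiplies area on $\sigma$. For each $y\in M$ let $\mu_{y}$ be the image of the measure
\[
\eta_{\varepsilon}(a(x,y))\,J^{2}\,j(x,y)\,dm(x,\sigma)
\]
under $(x,\sigma)\mapsto(d\Psi_{a}(\sigma),a)$. Thus $\mu_{y}$ is a measure on pairs consisting of a plane at $y$ and a parameter $a$. Integrals of smooth functions against $\mu_{y}$ depend smoothly on $y$. By a change of variables and (\ref{dual}),
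\begin{equation}
\int\!\!\int\mathcal{K}_{g_{a}}(h)(\sigma)\,d\mu_{y}(\sigma,a)\,dy=\int\eta_{\varepsilon}(a)\int\mathcal{K}_{g}(\Psi_{a}^{\ast}h)\,dm\,da=0, \label{smooth}
\end{equation}
where $dy$ is the volume element of $g$. Again this holds for compactly supported $h$ on covering spaces. Let $q(y)$ be the total mass of $\mu_{y}$. By Lemma \ref{density},
\begin{equation}
q\leq C/\varepsilon,\qquad\int_{M}q\,dy=1+O(\varepsilon), \label{mass}
\end{equation}
and $\left\vert K(\sigma)\right\vert \leq C\varepsilon$ on the support of $\mu_{y}$.

As in Chow and Hamilton \cite{CH}, we use the normal vector $n$ of a plane to turn tensors of curvature type in dimension 3 into symmetric 2-tensors, and use a positive one as the symbol of an elliptic operator. Let $\pi_{\sigma}=g-n\otimes n$ be the projection onto $\sigma$, and for $0<\delta\leq1$ set
\begin{align*}
Q_{0}  &  =\int n\otimes n\,d\mu_{y}, & Q  &  =Q_{0}+\delta g,\\
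A_{0}  &  =\int\pi_{\sigma}\,d\mu_{y}, & A  &  =A_{0}+2\delta g=(\tr Q)g-Q.
\end{align*}
The operators are
\[
L_{0}=A_{0}^{ij}\nabla_{i}\nabla_{j},\qquad L=A^{ij}\nabla_{i}\nabla_{j}=L_{0}+2\delta\Delta.
\]
The constants $C$ below never depend on $\varepsilon$ or $\delta$. The volume is almost invariant under these operators in the following sense.

\begin{lemma}
\label{stationary}Let $\Omega$ be a compact smooth domain in a covering space of $M$, with outward normal $\nu$. If $f$ is smooth and vanishes on $\partial\Omega$, then
\[
\left\vert \int_{\Omega}Lf-\int_{\partial\Omega}A(\nu,\nu)\,\partial_{\nu}f\right\vert \leq C_{\Omega}\sqrt{\varepsilon}\left\Vert f\right\Vert _{H^{1}(\Omega)}.
\]
The same holds for $L_{0}$ and $A_{0}$.
\end{lemma}

\begin{proof}
If $f$ is supported in the interior, then $\int\Delta f=0$. Taking $h=fg$ in (\ref{smooth}) and applying Lemma \ref{variations} yields
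\[
\left\vert \int Lf\right\vert =\left\vert \int L_{0}f\right\vert \leq C\varepsilon\int q\left(  \left\vert f\right\vert +\left\vert df\right\vert \right)  \leq C\sqrt{\varepsilon}\left\Vert f\right\Vert _{H^{1}},
\]
since $\int_{\Omega}q^{2}\leq C/\varepsilon$ by (\ref{mass}). In general, two integrations by parts identify the expression to be estimated with $\int_{\Omega}f\,\nabla_{i}\nabla_{j}A^{ij}$. This is continuous on $H_{0}^{1}(\Omega)$, where the functions supported in the interior are dense.
\end{proof}

\section{Convex slabs}

We use two deep results. By geometrization, a closed orientable irreducible 3-manifold whose fundamental group is infinite and contains no $\mathbb{Z}^{2}$ is hyperbolic \cite{Perelman}, \cite{BBBMP}. Since $X$ is diffeomorphic to $\mathbb{R}^{3}$, this applies to $M$. We identify $X$ equivariantly with $\mathbb{H}^{3}$ and compactify it by $S^{2}$. By the theorem of Kahn and Markovic \cite{KM}, in the form given by Bergeron and Wise \cite{BW}, any two distinct points of $S^{2}$ are separated by the limit set of a quasi-Fuchsian closed surface subgroup of $\Gamma$. Distances and second fundamental forms will still refer to $g$.

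\begin{proposition}
\label{slabs}Given a compact set $B\subset X$, there are finitely many subgroups $\Gamma_{k}\subset\Gamma$ and partitions $X=U_{k}^{0}\sqcup N_{k}\sqcup U_{k}^{1}$ into $\Gamma_{k}$-invariant sets such that

\begin{enumerate}
\item $U_{k}^{0}$ and $U_{k}^{1}$ are open and have disjoint closures

\item $N_{k}/\Gamma_{k}$ is a compact smooth domain whose boundary has positive definite second fundamental form with respect to the outward normal

\item $B\subset U_{k}^{1}$ for every $k$, and $X\setminus\bigcup_{k}U_{k}^{0}$ is compact.
\end{enumerate}
\end{proposition}

The slabs $N_{k}$ are supplied by

\begin{lemma}
\label{convex}Let $\Lambda\subset\Gamma$ be quasi-Fuchsian. Any set within bounded distance of an orbit $Z$ of $\Lambda$ lies in the interior of a $\Lambda$-invariant smooth domain $N$, with $N/\Lambda$ compact, whose boundary has positive definite second fundamental form.
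\end{lemma}

\begin{proof}
Since $g$ is bi-Lipschitz to the hyperbolic metric, $(X,g)$ is Gromov hyperbolic and $Z$ is quasiconvex in it. Given $x$, let $p\in Z$ be a nearest point and let $r=d(x,p)$. Write $\rho_{z}=d(\cdot,z)$. Then
\[
\rho_{z}(x)\geq r+d(p,z)-C\quad\text{for all }z\in Z.
\]
Indeed, if $t$ is the Gromov product of $x$ and $z$ at $p$, the point of $[p,x]$ at distance $t$ from $p$ is within bounded distance of $[p,z]$, hence of $Z$, so $t$ is bounded. Fix $s$ larger than the exponential volume growth rate of $X$ and let
\[
f=-\frac{1}{s}\log\sum_{z\in Z}e^{-s\rho_{z}},\qquad w_{z}=e^{s(f-\rho_{z})}.
\]
The function $f$ is $\Lambda$-invariant and $\sum w_{z}=1$. At $x$ we have
\[
\left\vert f-r\right\vert \leq C,\qquad w_{p}\geq C^{-1},\qquad w_{z}\leq Ce^{-sd(p,z)}.
\]
Since $0\leq\nabla^{2}\rho_{z}\leq Cg$ for $\rho_{z}\geq1$, the function $f$ is $C^{2}$ where $r>1$, with
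\[
df=\sum w_{z}\,d\rho_{z},\qquad\nabla^{2}f=\sum w_{z}\left(  \nabla^{2}\rho_{z}-s\,d\rho_{z}\otimes d\rho_{z}\right)  +s\,df\otimes df.
\]
The map $\exp_{x}^{-1}$ does not increase distances, so $\left\vert d\rho_{z}-d\rho_{p}\right\vert \leq2d(p,z)/r$. Hence $\left\vert df-d\rho_{p}\right\vert \leq C/r$, and a unit vector $v$ with $df(v)=0$ satisfies $\left\vert d\rho_{z}(v)\right\vert \leq C(1+d(p,z))/r$. Keeping only the Hessian of $\rho_{p}$, which is at least $(g-d\rho_{p}\otimes d\rho_{p})/r$, we find
\[
\nabla^{2}f(v,v)\geq\frac{1}{Cr}-\frac{C}{r^{2}}.
\]
Thus every sufficiently high level set of $f$ is regular and strictly convex, and it is compact modulo $\Lambda$. Approximate $f$ in $C^{2}$ near such a level by a smooth invariant function, and let $N$ be the sublevel set.
\end{proof}

\medskip

\begin{proof}[Proof of Proposition \ref{slabs}]
Let $\Lambda$ be quasi-Fuchsian. After passing to a subgroup of index at most two, it preserves each of the two discs $V^{0},V^{1}$ complementary to its limit set. The hyperbolic convex hull of the limit set is cocompact. Its complement in $X$ has two components $W^{0},W^{1}$, and $W^{i}\cup V^{i}$ is open in $X\cup S^{2}$. Choose $N$ containing the hull in its interior, and let $U^{i}=W^{i}\setminus N$. The first two properties hold. Since $N$ accumulates only on the limit set, $U^{i}\cup V^{i}$ is also open.

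Now let $\omega\in S^{2}$ and $o\in X$. Take points tending to $\omega$ on the hyperbolic ray from $o$, and move them into a fixed compact set by elements $\gamma_{n}\in\Gamma$. Along a subsequence, $\gamma_{n}\omega$ and $\gamma_{n}o$ converge to distinct points $\omega^{0},\omega^{1}\in S^{2}$, and $\gamma_{n}B$ converges to $\omega^{1}$. Choose $\Lambda$ with $\omega^{i}\in V^{i}$. For large $n$ we have $\omega\in\gamma_{n}^{-1}V^{0}$ and $B\subset\gamma_{n}^{-1}U^{1}$, and we use the partition translated by $\gamma_{n}^{-1}$. Finitely many of the discs $\gamma_{n}^{-1}V^{0}$ obtained in this way cover $S^{2}$, which gives the third property.
\end{proof}

\section{An integral estimate}

Fix a compact set $B$ which projects onto $M$, and apply Proposition \ref{slabs}. Let $\Omega$ be the disjoint union of the domains $N_{k}/\Gamma_{k}$. Its boundary is $\partial^{0}\Omega\sqcup\partial^{1}\Omega$, where $\partial^{i}\Omega$ faces the sets $U_{k}^{i}$. Its second fundamental form satisfies $II\geq2\kappa g$ for some $\kappa>0$. Let $\phi$ be the smooth solution of
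\[
L\phi=0\text{ in }\Omega,\qquad\phi=i\text{ on }\partial^{i}\Omega.
\]
Then $0\leq\phi\leq1$. Write $S=\nabla^{2}\phi$ and let $\cof S$ be its cofactor tensor, so that $\cof S(n,n)=\det(\left.  S\right\vert _{\sigma})$. Define $\mathcal{D}=-\left\langle Q,\cof S\right\rangle $ and
\[
D=\int_{\Omega}\mathcal{D},\qquad E=\int_{\Omega}A(d\phi,d\phi),\qquad F=\delta\int_{\Omega}\left\vert d\phi\right\vert ^{2}.
\]
Note that $2F\leq E$.

\begin{proposition}
\label{estimate}If $\varepsilon/\delta$ is sufficiently small, then
\[
D\leq C,\qquad E\leq C,\qquad E^{2}\leq C\left(  F+\varepsilon/\delta\right)  .
\]

\end{proposition}

The integrand $\mathcal{D}$ is nonnegative by Alexandrov's inequality for mixed discriminants. We need a quantitative form of this. At a point, diagonalize $Q$, with eigenvalues $\lambda_{1}\geq\lambda_{2}\geq\lambda_{3}\geq\delta$. Then $A$ has eigenvalues $\alpha_{i}=\tr Q-\lambda_{i}$, the smallest being $\alpha_{1}\geq2\delta$. Let $T_{ij}=\sqrt{\alpha_{i}\alpha_{j}}\,S_{ij}$.

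\begin{lemma}
\label{algebra}We have
\[
\left\vert T\right\vert ^{2}\leq12\,\frac{\lambda_{1}\alpha_{1}}{\lambda_{3}}\,\mathcal{D}.
\]

\end{lemma}

\begin{proof}
The equation $L\phi=0$ says that $\tr T=0$. If $T_{1},T_{2},T_{3}$ are the columns of $T$, it follows that $(\cof T)_{11}+(\cof T)_{22}=-\left\vert T_{3}\right\vert ^{2}$, and cyclically. Since $\lambda_{1}\alpha_{1}=\lambda_{1}\lambda_{2}+\lambda_{1}\lambda_{3}$, and cyclically,
\begin{align*}
\alpha_{1}\alpha_{2}\alpha_{3}\,\mathcal{D}  &  =-\sum\lambda_{i}\alpha_{i}(\cof T)_{ii}\\
&  =\lambda_{2}\lambda_{3}\left\vert T_{1}\right\vert ^{2}+\lambda_{1}\lambda_{3}\left\vert T_{2}\right\vert ^{2}+\lambda_{1}\lambda_{2}\left\vert T_{3}\right\vert ^{2}.
\end{align*}
Using $\tr T=0$ again, $\left\vert T\right\vert ^{2}\leq3(\left\vert T_{2}\right\vert ^{2}+\left\vert T_{3}\right\vert ^{2})$. The lemma now follows from $\alpha_{2}\alpha_{3}\leq4\lambda_{1}^{2}$.
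\end{proof}

\medskip

The next inequality takes the place of Reilly's formula \cite{Reilly}. Let $I=\int_{\partial\Omega}A(d\phi,d\phi)$.

\begin{lemma}
\label{reilly}For small $\varepsilon$,
\[
D+\kappa I\leq C\left(  F+\frac{\varepsilon}{\delta}E\right)  .
\]

\end{lemma}

\begin{proof}
We may discard any component of $\Omega$ on which $\phi$ is constant. Then $0<\phi<1$ in the interior and $d\phi\neq0$ on the boundary, by the strong maximum principle and the Hopf lemma.

Let $S^{a}$ be the Hessian of $\phi$ with respect to $g_{a}$, so that $\left\vert S^{a}-S\right\vert \leq C\varepsilon\left\vert d\phi\right\vert $. For a plane $\sigma$ with orthonormal basis $e_{1},e_{2}$, put $v=d\phi(e_{2})e_{1}-d\phi(e_{1})e_{2}$. Choose smooth functions $\psi_{\ell}$ on $[0,1]$ such that $\psi_{\ell}^{\prime}$ vanishes near the endpoints, equals $1$ on $[1/\ell,1-1/\ell]$, and is monotone on each of the two remaining intervals. With $f=\psi_{\ell}(\phi)$, the tensor $h=df\otimes df$ is supported in the interior of $\Omega$. By (\ref{smooth}) and Lemma \ref{variations},
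\[
\int_{\Omega}\int\left[  (\psi_{\ell}^{\prime})^{2}\det(\left.  S^{a}\right\vert _{\sigma})+\psi_{\ell}^{\prime}\psi_{\ell}^{\prime\prime}\,S^{a}(v,v)\right]  d\mu_{y}\,dy=0.
\]
Let $\ell\rightarrow\infty$, keeping $\varepsilon$ and $\delta$ fixed. The measures $\psi_{\ell}^{\prime}\psi_{\ell}^{\prime\prime}\,dt$ tend to point masses $\frac{1}{2}$ at $0$ and $-\frac{1}{2}$ at $1$. On the boundary $v$ is tangential, and $S(v,v)$ equals $-\left\vert d\phi\right\vert II(v,v)$ on $\partial^{0}\Omega$ and $\left\vert d\phi\right\vert II(v,v)$ on $\partial^{1}\Omega$. For small $\varepsilon$, replacing $S$ by $S^{a}$ changes this by at most $\kappa\left\vert d\phi\right\vert \left\vert v\right\vert ^{2}$. Since $\int\left\vert v\right\vert ^{2}d\mu_{y}=A_{0}(d\phi,d\phi)$, the coarea formula gives
\begin{equation}
\int_{\Omega}\int\det(\left.  S^{a}\right\vert _{\sigma})\,d\mu_{y}\,dy\geq\frac{\kappa}{2}\int_{\partial\Omega}A_{0}(d\phi,d\phi). \label{r1}
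\end{equation}
Reilly's formula for a function which is locally constant on the boundary is
\begin{equation}
\int_{\Omega}\tr\cof S=\frac{1}{2}\int_{\Omega}\operatorname{Ric}(\nabla\phi,\nabla\phi)+\frac{1}{2}\int_{\partial\Omega}(\tr II)\left\vert d\phi\right\vert ^{2}. \label{r2}
\end{equation}

It remains to remove the parameter $a$ from (\ref{r1}). If $b_{1},b_{2},b_{3}$ is the eigenbasis of $Q$, then $\int\left\vert \pi_{\sigma}b_{i}\right\vert ^{2}d\mu_{y}\leq\alpha_{i}$, and hence
\[
\int\left\vert \left(  \left.  S\right\vert _{\sigma}\right)  \right\vert d\mu_{y}\leq\sum_{i,j}\left\vert S_{ij}\right\vert \int\left\vert \pi_{\sigma}b_{i}\right\vert \left\vert \pi_{\sigma}b_{j}\right\vert d\mu_{y}\leq3\left\vert T\right\vert .
\]
Therefore
\[
\int\det(\left.  S^{a}\right\vert _{\sigma})\,d\mu_{y}\leq\left\langle Q_{0},\cof S\right\rangle +C\varepsilon\left\vert T\right\vert \left\vert d\phi\right\vert +C\varepsilon^{2}q\left\vert d\phi\right\vert ^{2}.
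\]
By (\ref{mass}) we have $\lambda_{1}/\lambda_{3}\leq C/(\varepsilon\delta)$, and also $2\delta\left\vert d\phi\right\vert ^{2}\leq\alpha_{1}\left\vert d\phi\right\vert ^{2}\leq A(d\phi,d\phi)$. So Lemma \ref{algebra} bounds the last two terms by
\[
\frac{1}{2}\mathcal{D}+C\frac{\varepsilon}{\delta}A(d\phi,d\phi).
\]
Adding $\delta$ times (\ref{r2}) to (\ref{r1}) now gives
\[
-\frac{1}{2}D+C\frac{\varepsilon}{\delta}E\geq\frac{\kappa}{2}I-CF,
\]
as required.
\end{proof}

\medskip

\begin{proof}[Proof of Proposition \ref{estimate}]
Apply Lemma \ref{stationary} to a fixed function which vanishes on $\partial\Omega$ and has normal derivative $1$. Since $\int_{\Omega}\tr A\leq C$, we get $\int_{\partial\Omega}A(\nu,\nu)\leq C$. Next apply it to $f=\phi(1-\phi)$. Here $Lf=-2A(d\phi,d\phi)$, $\partial_{\nu}f=-\left\vert d\phi\right\vert $ and $\left\Vert f\right\Vert _{H^{1}}\leq C(1+\sqrt{E/\delta})$, so
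\[
2E\leq\int_{\partial\Omega}A(\nu,\nu)\left\vert d\phi\right\vert +C\sqrt{\varepsilon/\delta}\,(1+E)\leq C\sqrt{I}+C\sqrt{\varepsilon/\delta}\,(1+E).
\]
For small $\varepsilon/\delta$, this and Lemma \ref{reilly} give
\[
E^{2}\leq C\left(  F+\frac{\varepsilon}{\delta}E+\frac{\varepsilon}{\delta}\right)  .
\]
Since $2F\leq E$, we obtain $E\leq C$, and the other two bounds follow.
\end{proof}

\section{Vanishing of the energy}

The term $F$ is the part of the energy due to the added Laplacian. The operator $L_{0}$ need not be symmetric, so we cannot dispose of $F$ by minimization. Instead we use the bound on $D$ together with an interchange of weak limits, as in Grothendieck's double limit criterion.

\begin{proposition}
\label{vanishing}There is a sequence of pairs $(\varepsilon,\delta)$ along which $\varepsilon/\delta\rightarrow0$ and $E\rightarrow0$.
\end{proposition}

\begin{proof}
Let $\delta_{i}=1/i$, and let $\phi_{i}$, $\mathcal{D}_{i}$, $F_{i}$ correspond to $(\varepsilon,\delta_{i})$. Proposition \ref{estimate} applies to each $i$ once $\varepsilon$ is small enough. Put
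\[
\tau_{i}=2\delta_{i}\Delta\phi_{i}=-L_{0}\phi_{i}.
\]
In general $\left\vert \Delta\phi\right\vert \leq\sqrt{3}\left\vert T\right\vert /\alpha_{1}$ and $\lambda_{1}\leq q+1$, so Lemma \ref{algebra} gives $\tau_{i}^{2}\leq72(q+1)\mathcal{D}_{i}$. Fix a smooth function $\phi_{\ast}$ with the same boundary values as the $\phi_{i}$, and set
\[
\theta_{i}=\frac{\tau_{i}}{q+1},\qquad u_{i}=\phi_{i}-\phi_{\ast}.
\]
These have norm at most $C$ in the Hilbert space $L^{2}(\Omega,(q+1)\,dy)$. Since $u_{j}$ vanishes on the boundary,
\[
\left\langle \theta_{i},u_{j}\right\rangle =-2\delta_{i}\int_{\Omega}\left\langle d\phi_{i},du_{j}\right\rangle .
\]
Also $\int\left\vert d\phi_{i}\right\vert ^{2}\leq C/\delta_{i}$, and therefore
\begin{equation}
\left\vert \left\langle \theta_{i},u_{j}\right\rangle \right\vert \leq C\sqrt{\delta_{i}/\delta_{j}},\qquad\left\vert \left\langle \theta_{i},u_{i}\right\rangle +2F_{i}\right\vert \leq C\sqrt{\delta_{i}}. \label{pairing}
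\end{equation}
For $w=u_{i}-u_{j}$ we have
\[
L_{0}(w^{2})=2A_{0}(dw,dw)-2w(\tau_{i}-\tau_{j}).
\]
The function $w^{2}$ and its normal derivative vanish on $\partial\Omega$. By Lemma \ref{stationary},
\begin{equation}
\left\langle \theta_{i}-\theta_{j},u_{i}-u_{j}\right\rangle \geq-C\sqrt{\varepsilon/\min(\delta_{i},\delta_{j})}. \label{monotone}
\end{equation}

By a diagonal argument, choose a sequence $\varepsilon\rightarrow0$ along which each $F_{i}$, and each inner product of two of the vectors $\theta_{1},u_{1},\theta_{2},u_{2},\ldots$, converges. The limiting inner products form a positive semidefinite matrix. They are therefore the inner products of bounded sequences in a single Hilbert space. We continue to write $\theta_{i}$, $u_{i}$ for these sequences and $F_{i}$ for the limits. Then (\ref{pairing}) still holds, and (\ref{monotone}) holds with $0$ on the right. Combining them,
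\begin{equation}
2F_{i}+2F_{j}\leq-\left\langle \theta_{i},u_{j}\right\rangle -\left\langle \theta_{j},u_{i}\right\rangle +C\sqrt{\delta_{i}}+C\sqrt{\delta_{j}}. \label{double}
\end{equation}
Pass to a subsequence of indices along which $\theta_{i}$ and $u_{i}$ converge weakly to $\theta$ and $u$. The first inequality in (\ref{pairing}) shows that $\left\langle \theta,u_{j}\right\rangle =0$ for every $j$, so $\left\langle \theta,u\right\rangle =0$. Letting $j\rightarrow\infty$ in (\ref{double}) gives
\[
2F_{i}\leq-\left\langle \theta_{i},u\right\rangle +C\sqrt{\delta_{i}},
\]
and the right side tends to $0$ as $i\rightarrow\infty$. Hence we may choose $i$, and then $\varepsilon$, to make both $F$ and $\varepsilon/\delta$ as small as we please. Now apply Proposition \ref{estimate}.
\end{proof}

\section{Existence of the deformation\label{final}}

\begin{proof}[Proof of Theorem \ref{main}]
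Take $(\varepsilon,\delta)$ as in Proposition \ref{vanishing}. Let $\tilde{\phi}_{k}$ be the lift of $\phi$ to $N_{k}$, extended to $X$ by the value $i$ on $U_{k}^{i}$. Fix a smooth $\psi:[0,1]\rightarrow\lbrack0,1]$ which is $0$ near $0$ and $1$ near $1$, and let
\[
\zeta=\prod_{k}\psi(\tilde{\phi}_{k}).
\]
This function is smooth, equals $1$ on $B$, and is supported in the fixed compact set $X\setminus\bigcup U_{k}^{0}$. That set maps to each $X/\Gamma_{k}$ with bounded multiplicity. Since $L\psi(\phi)=\psi^{\prime\prime}(\phi)A(d\phi,d\phi)$, the product rule gives
\[
\int_{X}\left(  \left\vert L\zeta\right\vert +A(d\zeta,d\zeta)\right)  \leq CE.
\]
Let $\rho$ be the distance from a fixed point of $X$. Then $L\rho^{2}\geq2\tr A\geq4q$, and
\[
L(\zeta\rho^{2})=\zeta L\rho^{2}+2A(d\zeta,d\rho^{2})+\rho^{2}L\zeta.
\]
By (\ref{mass}) and the Cauchy--Schwarz inequality,
\[
\int_{X}L(\zeta\rho^{2})\geq4\int_{M}q\,dy-C\left(  \sqrt{E}+E\right)  \rightarrow4.
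\]
On the other hand, Lemma \ref{stationary} on a fixed large ball shows that
\[
\left\vert \int_{X}L(\zeta\rho^{2})\right\vert \leq C\sqrt{\varepsilon}\left(  1+\sqrt{E/\delta}\right)  \rightarrow0.
\]
This contradiction shows that the measure $m$ does not exist. Hence some $\mathcal{K}_{g}(h)$ is everywhere positive.
\end{proof}

\medskip

\begin{proof}[Proof of Corollary \ref{spaces}]
The set $\mathcal{M}^{\leq0}$ is closed in the space of all metrics, and $\mathcal{M}^{<0}$ is dense in it by the theorem.

Let $g\in\mathcal{M}^{\leq0}$, let $\mathcal{K}_{g}(h)>0$, and let $\mathcal{U}$ be a neighborhood of $g$. By (\ref{taylor}) there is $t_{0}>0$, which we may take arbitrarily small, such that $g^{\prime}+th\in\mathcal{M}^{<0}$ for $0<t\leq t_{0}$ and all $g^{\prime}\in\mathcal{M}^{\leq0}$ near $g$. Having fixed a small $t_{0}$, choose a convex neighborhood $\mathcal{V}$ of $g$ on which this holds, so small that $\mathcal{V}+[0,t_{0}]h\subset\mathcal{U}$ and $\mathcal{V}+t_{0}h\subset\mathcal{M}^{<0}$. Translating by $t_{0}h$ and then contracting linearly contracts $\mathcal{V}\cap\mathcal{M}^{\leq0}$ inside $\mathcal{U}\cap\mathcal{M}^{\leq0}$. This is local contractibility.

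The condition $\mathcal{K}_{g}(h)>0$ is open in $g$ and convex in $h$. A partition of unity on the metrizable space $\mathcal{M}^{\leq0}$ therefore gives a continuous choice $h(g)$. By (\ref{taylor}) and a second partition of unity, there is a continuous $t(g)>0$ such that
\[
H_{s}(g)=g+s\,t(g)\,h(g)
\]
lies in $\mathcal{M}^{<0}$ for $0<s\leq1$. The homotopy $H_{s}$ preserves both spaces, so $H_{1}$ is a homotopy inverse to the inclusion.
\end{proof}

\section{Conclusion}

By averaging, the tensor $h$ in Theorem \ref{main} may be taken invariant under all isometries of $g$. The theorem also shows that a nonpositively curved metric on a closed hyperbolic 3-manifold is a smooth limit of metrics with Anosov geodesic flow. By rounding off the cones first, it applies to Euclidean cone metrics on such a manifold which are singular along a link and have angles greater than $2\pi$: these are Gromov--Hausdorff limits of negatively curved Riemannian metrics. For angles at most $\pi$, deformations to hyperbolic cone metrics were constructed by Porti and Weiss \cite{PW}.

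Our argument uses geometrization and does not give a new proof of it. The dimension is essential in Lemma \ref{algebra}, since in dimension 4 the sum of the determinants of $S$ on two complementary planes can be positive when the sum of the traces is zero. When $\pi_{1}(M)$ contains $\mathbb{Z}^{2}$, we do not know whether every nonpositively curved metric can be perturbed, keeping the curvature nonpositive, to one which is negatively curved in the interior of each hyperbolic piece.

\begin{thebibliography}{99}

\bibitem{Aubin}T. Aubin, \emph{M\'{e}triques riemanniennes et courbure}, J. Differential Geom. \textbf{4} (1970), 383--424.

\bibitem{BW}N. Bergeron and D. T. Wise, \emph{A boundary criterion for cubulation}, Amer. J. Math. \textbf{134} (2012), 843--859; arXiv:0908.3609.

\bibitem{BBBMP}L. Bessi\`{e}res, G. Besson, M. Boileau, S. Maillot and J. Porti, \emph{Geometrisation of 3-manifolds}, EMS Tracts in Mathematics 13, 2010.

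\bibitem{BDS}J.-P. Bourguignon, A. Deschamps and P. Sentenac, \emph{Conjecture de H. Hopf sur les produits de vari\'{e}t\'{e}s}, Ann. Sci. \'{E}cole Norm. Sup. \textbf{5} (1972), 277--302.

\bibitem{CH}B. Chow and R. S. Hamilton, \emph{The cross curvature flow of 3-manifolds with negative sectional curvature}, Turkish J. Math. \textbf{28} (2004), 1--10.

\bibitem{Ehrlich}P. Ehrlich, \emph{Metric deformations of curvature I, II}, Geom. Dedicata \textbf{5} (1976), 1--23 and 147--161.

\bibitem{FO}F. T. Farrell and P. Ontaneda, \emph{The space of nonpositively curved metrics of a negatively curved manifold}, J. Differential Geom. \textbf{99} (2015), 285--311; arXiv:1110.6347.

\bibitem{Hamilton}R. S. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. \textbf{24} (1986), 153--179.

\bibitem{HKM}H. Helling, A. C. Kim and J. L. Mennicke, \emph{A geometric study of Fibonacci groups}, J. Lie Theory \textbf{8} (1998), 1--23.

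\bibitem{KM}J. Kahn and V. Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. \textbf{175} (2012), 1127--1190.

\bibitem{Perelman}G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159; \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.

\bibitem{PW}J. Porti and H. Weiss, \emph{Deforming Euclidean cone 3-manifolds}, Geom. Topol. \textbf{11} (2007), 1507--1538.

\bibitem{Reilly}R. C. Reilly, \emph{Applications of the Hessian operator in a Riemannian manifold}, Indiana Univ. Math. J. \textbf{26} (1977), 459--472.

\bibitem{Strake}M. Strake, \emph{Curvature increasing metric variations}, Math. Ann. \textbf{276} (1987), 633--641.

\bibitem{Sullivan}D. Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. \textbf{36} (1976), 225--255.

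\end{thebibliography}

\end{document}
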